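\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\spr}{spr}
\newtheorem{oq}{Open Question}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Linear Size Spanners are Polynomially Worse than Emulators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Abboud and Bodwin proved that spanners on $O(n^{4/3-\eps})$ edges must, in the worst case, distort distances by an additive $+n^{\delta}$. The right value of $\delta$ is unknown. In the most studied case, that of $O(n)$ edges, the best lower bounds on the error are $\Omega(n^{3/17})$ for spanners and $\Omega(n^{1/14})$ for emulators.

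We raise the spanner bound to $n^{3/14-o(1)}$. Every graph has a linear size emulator with error $O(n^{0.191})$, so this separates the two objects by a polynomial factor. We also raise the emulator bound to $\Omega(n^{1/9}/\log n)$, as one end of an explicit tradeoff that covers every size exponent between $1$ and $4/3$.

Our main tool is a \emph{multiscale} obstacle product, in which paths that lie far apart in an inner graph may travel together for a long time in the outer graph. This product is efficient enough that we gain by applying it twice.
\end{abstract}

\section{Introduction}

A \emph{$+k$ spanner} of an undirected unweighted graph $G$ is a subgraph $H$ with $\dist_H(u,v)\le\dist_G(u,v)+k$ for all nodes $u,v$. A \emph{$+k$ emulator} is an arbitrary weighted graph $H$ on the same nodes with $\dist_G\le\dist_H\le\dist_G+k$. Every $n$ node graph has a $+2$ spanner on $\widetilde O(n^{3/2})$ edges \cite{ACIM} and a $+6$ spanner on $O(n^{4/3})$ edges \cite{BKMP}. Abboud and Bodwin \cite{AB} showed that this sequence cannot continue: for each $\eps>0$, spanners and emulators on $O(n^{4/3-\eps})$ edges need error $\Omega(n^\delta)$ for some $\delta>0$.

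Their theorem turned attention to the value of $\delta$, above all at linear size, where they obtained the exponent $1/22$. For spanners this was raised to $1/11$ by Huang and Pettie \cite{HP}, to $2/21$ by Lu, Vassilevska Williams, Wein, and Xu \cite{LVWX}, to $1/7$ by Bodwin and Hoppenworth \cite{BH22}, and to $3/17$ by Bodwin, Hoppenworth, Vassilevska Williams, Wein, and Xu \cite{BHVWX}. For emulators it was raised to $1/18$ \cite{HP}, $2/29$ \cite{LVWX}, and $1/14$ \cite{BHVWX}. The best upper bounds are $O(n^{0.403})$ for spanners, due to Tan and Zhang \cite{TZ}, and $O(n^{0.191})$ for emulators, due to Hoppenworth \cite{Hop}. Since $3/17<0.177$, these results leave open even whether the two problems have different answers.

\begin{oq}\label{oq}
What are the optimal error exponents for spanners and for emulators on $O(n)$ edges? Are they equal?
\end{oq}

\subsection{Our Results}

Our main result improves the spanner exponent to $3/14>0.214$.

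\begin{theorem}\label{thm:span}
There are constants $c,C>0$ such that, for all large $n$ and all $1\le\rho\le n^{c}$, there is an $n$ node graph on which every spanner with at most $\rho n$ edges has additive error at least
$$n^{3/14}\big/\big(\rho\, 2^{\sqrt{\log n}}\big)^{C}.$$
\end{theorem}

Thus $n^{1+o(1)}$ edges force error $n^{3/14-o(1)}$. Together with the upper bound of \cite{Hop}, this answers the second half of Open Question \ref{oq}: the exponents are different.

Our second result concerns emulators, and hence also spanners, over the whole range of the Abboud--Bodwin theorem.

\begin{theorem}\label{thm:emul}
Fix $0<\eps\le 1/3$ and an even integer $d\ge2$ such that
$$\delta:=\frac{(3d+4)\eps-4/3}{(d+1)(d+4)}>0.$$
For every constant $C$ and all large $n$, there is an $n$ node graph on which every emulator with at most $Cn^{4/3-\eps}$ edges has additive error $\Omega(n^{\delta}/\log n)$. In particular ($\eps=1/3$, $d=2$), linear size emulators need error $\Omega(n^{1/9}/\log n)$.
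\end{theorem}

Neither theorem matches the known upper bound, so the first half of Open Question \ref{oq} remains open.

\section{The Construction}

This section proves Theorem \ref{thm:span}. We begin with an informal account of the construction and of what it takes from earlier work.

\subsection{Technical Overview}

The obstacle product of \cite{AB} replaces the nodes of an \emph{outer} graph by copies of an \emph{inner} graph, and its edges by long paths. It comes with a family of edge disjoint shortest paths, which we call \emph{wires}. A sparse subgraph damages some wire in many inner graphs. A path between the ends of that wire must then either pay for a detour in each of them, or pay for leaving the wire's route in the outer graph. As in \cite{HP,BH22,BHVWX}, our basic inner graph is a version of the lattice graph of Coppersmith and Elkin \cite{CE}.

In those products, two wires that meet in an inner graph go their separate ways within a step or two. This takes an outer graph of high degree, which is expensive. But if it costs $s$ to move from one wire to another inside the inner graph, then the two can safely stay together for about $s$ steps, since the move saves only about $s$ detours. We therefore separate nearby wires at every step and distant wires only rarely. Overlapping paths whose steps depend on the layer were introduced for hopsets and shortcut sets by Bodwin and Hoppenworth \cite{BH23} and developed in \cite{VXX,HXX}. What we add is to match the overlap to the metric of the inner graph.

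Overlap permits a new attack. A path may ride a neighboring wire until that wire leaves the route, and then jump to the translate of it that has just arrived in the same place. We prevent this by keeping only a random $1/16$ of the translates.

We apply the product twice. Up to lower order factors, the parameters are as follows.
\begin{center}
\begin{tabular}{l|cccc}
 & outer dimension & wires & wire length & error forced\\ \hline
lattice graph $G_0$ & -- & $L^2$ & $L^2$ & $1$\\
first product $G_1$ & $1$ & $L^3$ & $L^3$ & $L$\\
second product $G_2$ & $2$ & $L^9$ & $L^5$ & $L^3$
\end{tabular}
\end{center}
So $G_2$ has about $L^{14}$ nodes and forces error about $L^3$. The second product is affordable because the $L^3$ wires of $G_1$ fall into only about $L$ classes that need to be separated at once.

\subsection{Starting Point}

Throughout this section $h$ is a large integer, and
$$\beta=2^h,\qquad L=\beta^h,\qquad A\text{ is an integer with }\beta^4\le A\le L^{1/10}.$$
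Implied constants are absolute, and $[m]=\{1,\dots,m\}$. Our graphs are undirected with positive integer edge lengths. At the end we subdivide each edge into unit edges, and $\|G\|$ denotes the number of nodes after this subdivision.

\begin{definition}[Wired graph]
A \emph{wired graph} is a graph $G$ with a set $W$ of edge disjoint paths, called \emph{wires}. Every wire has the same number $M$ of \emph{marked} edges. Wire $a$ runs from $s_a$ to $t_a$ and comes with a \emph{potential} $\phi_a:V(G)\to\R$. The \emph{$a$-slack} of a walk $\omega$ from $v$ to $v'$ of length $|\omega|$ is
$$\slk_a(\omega)=|\omega|-\phi_a(v')+\phi_a(v).$$
We require that $\slk_a(\omega)\ge0$ for all walks $\omega$, and that $\slk_a(a)=0$.

The graph is \emph{$E$-rigid} if, for each $a\in W$, every walk from $s_a$ to $t_a$ that avoids a fraction $\alpha$ of the marked edges of $a$ has $a$-slack at least $\alpha E$. Its \emph{overhead} is $\ov(G)=\|G\|/(M|W|)$, and its \emph{spread} is $\spr(G)=\max_a|a|-\min_a|a|$.
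\end{definition}

Slack is additive along a walk, and the two traversals of an edge have slacks that sum to twice its length. A walk $\omega$ from $s_a$ to $t_a$ has $a$-slack $|\omega|-|a|$, so wires are shortest paths. Removing wires from $W$, without changing $G$, preserves rigidity.

\begin{claim}\label{cl:count}
If $G$ is $E$-rigid, then every subgraph of its subdivision with at most $\|G\|/(2\ov(G))$ edges has additive error at least $E/2$.
\end{claim}
\begin{proof}
The subgraph has at most $M|W|/2$ edges. So for some wire $a$, it contains at most half of the marked edges of $a$ in full. A simple path from $s_a$ to $t_a$ in the subgraph avoids the others.
\end{proof}

Our first wired graph $G_0$ depends on an integer $g\ge A$, to be fixed later.
\begin{itemize}
\item \emph{The nodes} are the integer triples $(k,p,r)$ with $0\le k\le g$, $0\le p<2Ag$, and $0\le r<A^5$.
\item \emph{The wires} are indexed by the integer triples $(u,p,r)$ with $0\le u<A$, $0\le p<Ag$, and $0\le r<A^5$. We call $u$ the \emph{direction}. The wire starts at $(0,p,r)$ and makes $g$ moves of the form
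$$(k,p,r)\to(k+1,p+u,r'),\qquad r'=(r+u^2)\bmod A^5.$$
\item \emph{The edges} are these moves, and all are marked. The move above has length $1+(u^2+r-r')/A^5\in\{1,2\}$.
\item \emph{The potential} of a wire of direction $u$ is $k+(2up-u^2k-r)/A^5$.
\end{itemize}

\begin{lemma}\label{lem:grid}
$G_0$ is an $A^{-5}$-rigid wired graph with $A^7g$ wires, $M=g$, $\ov(G_0)\le6/A$, and $\spr(G_0)\le g/A^3+1$. If $a,b$ have directions $u,u'$, then $\slk_a(b)=g(u-u')^2/A^5$. Along any walk $\omega$, the function $P_u(k,p,r)=p-uk$ changes by at most $A^5\slk_a(\omega)$.
\end{lemma}
\begin{proof}
By substitution, a move of direction $u'$ has $a$-slack $(u-u')^2/A^5$. Its reversal therefore has $a$-slack at least $1$. Either traversal changes $P_u$ by $|u-u'|$ in absolute value. This proves the last two statements. It also shows that every walk from $s_a$ to $t_a$ other than $a$ has $a$-slack at least $A^{-5}$. Finally, there are at most $4A^6g^2$ nodes, and each wire has at most $g/A^3+1$ edges of length $2$. This gives the overhead and the spread.
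\end{proof}

\subsection{The Multiscale Obstacle Product}

Let $(G,W)$ be an $E$-rigid wired graph with $M$ marked edges per wire. The product takes a dimension $d\in\{1,2\}$, a number of levels $\nu\le2h$, and positive integers $\lambda,q$. Put $m=\beta^\nu$. It also takes a \emph{slope} $\tau_w\in\R^d$ for each $w\in W$ and, for each level $i\in[\nu]$,
\begin{itemize}
\item a \emph{step} $f_i(w)\in\{0,\dots,B_i\}^d$ for each $w\in W$, and
\item a \emph{toll function} $c_i:\Z^d\to\Z_{\ge0}$. We abbreviate $c_i(f_i(w))$ to $c_i(w)$.
\end{itemize}
Define
$$\sigma_i(a,b)=c_i(b)-c_i(a)-\langle\tau_a,f_i(b)-f_i(a)\rangle .$$
Let $K_i$ be an integer upper bound on all the values $c_i(w)$ and $\sigma_i(a,b)$, and set
$$X=m\sum_iB_i/\beta^{i-1},\qquad K=\sum_iK_i/\beta^{i-1}.$$

Let $D_i(a)$ be the set of wires that have the same steps as $a$ at levels $1,\dots,i$. For distinct $b,b'\in D_1(a)$, the \emph{link} from $b$ to $b'$ costs the least $a$-slack of a walk from $s_b$ to $t_{b'}$. Let $\mu_a(b,b')$ be the least total cost of a sequence of links, within $D_1(a)$, that leads from $b$ to $b'$.

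\begin{lemma}\label{lem:prod}
Suppose that $|W|,X,q\le L^{O(1)}$, and that for all $a,b\in W$ and $i\in[\nu]$:
\begin{enumerate}
\item[(C1)] $\sigma_i(a,b)>0$ whenever $f_i(a)\ne f_i(b)$;
\item[(C2)] $\slk_a(b)\le\lambda\sigma_1(a,b)/2$;
\item[(C3)] $\mu_a(w,w')\ge\beta^{i+1}E$ for all distinct $w,w'\in D_i(a)$;
\item[(C4)] $\lambda q\ge2mE$.
\end{enumerate}
Then the graph $G'$ built below is a $2^{-\nu}mE$-rigid wired graph. It has at most $X^dq|W|$ wires, each with $mM$ marked edges, and
$$\spr(G')\le\lambda mK,\qquad \ov(G')\le128\ov(G)+\frac{\spr(G)+2\lambda K+\lambda q}{M}.$$
\end{lemma}

Level $i$ is \emph{active} at time $j\in[m]$ if $\beta^{i-1}$ divides $j$. For any quantity indexed by levels, a superscript $(j)$ denotes its sum over the levels active at time $j$. For example, $\sum_jB^{(j)}=X$ and $\sum_jK^{(j)}=mK$.

\paragraph{The cells.} For each $j\in[m]$, $x\in\{0,\dots,2X-1\}^d$, and $z\in\Z_q$, take a copy of $G$ and call it the \emph{cell} $(j,x,z)$.

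\paragraph{The wires.} A \emph{candidate} consists of a \emph{label} $w\in W$ and an \emph{origin} $(x,z)\in\{0,\dots,X-1\}^d\times\Z_q$. Its $j$th cell is
$$\Big(j,\ x+\sum_{j'<j}f^{(j')}(w),\ z+\sum_{j'<j}c^{(j')}(w)\Big).$$
We retain the candidates given by Claim \ref{cl:thin} below, and add $m$ new edges, called \emph{connectors}, for each of them. The $j$th connector leads from $t_w$ in the $j$th cell to $s_w$ in the next cell. The last one ends at a new private node, which in calculations we treat as the node $s_w$ of an $(m+1)$st cell. With $\ell=\max_{a\in W}|a|$, the $j$th connector has length
$$\ell-|w|+\lambda\big(K^{(j)}+q+c^{(j)}(w)\big).$$
A retained candidate gives a wire of $G'$ that alternates between copies of $w$ and connectors. Its marked edges are those of its copies of $w$. A label and a cell determine the origin, so these wires are edge disjoint.

\begin{claim}\label{cl:thin}
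One can retain at least $1/32$ of the candidates so that the following holds. Suppose $f_i(a)\ne f_i(b)$, and let $\eta=(f_i(a)-f_i(b),\,c_i(a)-c_i(b))$. Then for every $\xi\in\Z^d\times\Z_q$, at most $\beta/2$ of the points $\xi,\xi+\eta,\dots,\xi+(\beta-1)\eta$ are origins of retained candidates with label $b$.
\end{claim}
\begin{proof}
Retain each candidate independently with probability $1/16$. With probability at least $1/32$, we retain at least a $1/32$ fraction. The $\beta$ points of a progression are distinct, so it violates the claim with probability at most $2^\beta16^{-\beta/2}=2^{-2^h}$. Only $L^{O(1)}=2^{O(h^2)}$ choices of $(a,b,i,\xi)$ give a progression that contains an origin. A union bound finishes the proof.
\end{proof}

\paragraph{The potentials.} For a wire with label $a$, the node $v$ of cell $(j,x,z)$ has potential $\phi_a(v)+\lambda\langle\tau_a,x\rangle+o_j$, where $o_1=0$ and
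$$o_{j+1}=o_j+\ell+\lambda\big(K^{(j)}+q+c^{(j)}(a)-\langle\tau_a,f^{(j)}(a)\rangle\big).$$
This depends only on the label, so we continue to speak of $a$-slack.

\paragraph{Proof of Correctness.}
Inside a cell, slack is the same as in $G$. By substitution, a forward traversal of a $j$th connector with label $b$ has $a$-slack
\begin{equation}\label{eq:fwd}
\lambda\sigma^{(j)}(a,b)-\slk_a(b)\ \ge\ \lambda\sigma^{(j)}(a,b)/2\ \ge\ \slk_a(b)\ \ge\ 0,
\end{equation}
where we used (C1), (C2), and the fact that level $1$ is always active. This slack is at most $\lambda K^{(j)}$. So a backward traversal has $a$-slack at least
\begin{equation}\label{eq:bwd}
\lambda K^{(j)}+2\lambda q.
\end{equation}
The left side of \eqref{eq:fwd} vanishes for $b=a$. Hence $G'$ is a wired graph.

The length of a wire depends on its label only through $\lambda\sum_jc^{(j)}(w)\in[0,\lambda mK]$, which bounds the spread. The cells contribute $m(2X)^dq\|G\|$ to $\|G'\|$, and the connectors of one wire contribute at most $m(\spr(G)+2\lambda K+\lambda q)$. There are at least $X^dq|W|/32$ wires, so the overhead is as stated.

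It remains to prove rigidity. Fix a wire with label $a$, and a walk $\omega$ from its start to its end. We may assume that $\omega$ has slack less than $mE$.

\begin{claim}\label{cl:faithful}
The walk $\omega$ uses exactly $m$ connectors, all forward, and visits the same cells as the wire. The labels $b_1,\dots,b_m$ of these connectors lie in $D_1(a)$, and $b_m=a$.
\end{claim}
\begin{proof}
Backward traversals are excluded by \eqref{eq:bwd} and (C4). So $\omega$ uses one connector for each $j$, and $b_m=a$ because the final node is private. Since $\omega$ and the wire have the same ends,
$$\sum_jf^{(j)}(b_j)=\sum_jf^{(j)}(a),\qquad \sum_jc^{(j)}(b_j)\equiv\sum_jc^{(j)}(a)\pmod q.$$
Thus $\sum_j\sigma^{(j)}(a,b_j)$ is a nonnegative integer multiple of $q$. If it were positive, \eqref{eq:fwd} would give slack at least $\lambda q/2\ge mE$. So it is zero. By (C1), each $b_j$ has the same steps as $a$ at all levels active at time $j$.
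\end{proof}

Put $b_0=a$. In its $j$th cell, $\omega$ walks from $s_{b_{j-1}}$ to $t_{b_j}$. For $I\subseteq[m]$, let $\kappa(I)$ be the total slack of these subwalks over those $j\in I$ with $b_{j-1}\ne b_j$.

\begin{claim}\label{cl:away}
$\kappa([m])\ge2^{1-\nu}E\cdot|\{j:b_j\ne a\}|$.
\end{claim}
\begin{proof}
An \emph{$i$-block} is an interval $\{k\beta^i+1,\dots,(k+1)\beta^i\}\subseteq[m]$. We show by induction on $i\in[\nu]$ that every $i$-block $I$ satisfies
\begin{equation}\label{eq:block}
\kappa(I)\ge2^{1-i}E\cdot|\{j\in I:b_j\notin D_i(a)\}|.
\end{equation}
For $i=1$ the right side is zero. Let $i\ge2$. Summing the induction hypothesis over the $\beta$ sub-blocks of $I$ gives
\begin{equation}\label{eq:sub}
\kappa(I)\ge2^{2-i}E\cdot|\{j\in I:b_j\notin D_{i-1}(a)\}|.
\end{equation}
If two distinct members of $D_{i-1}(a)$ occur as labels in $I$, then $\kappa(I)\ge\beta^iE$ by (C3), and \eqref{eq:block} holds. If no member of $D_{i-1}(a)\setminus D_i(a)$ occurs, then \eqref{eq:block} follows from \eqref{eq:sub}.

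Otherwise exactly one member $b$ of $D_{i-1}(a)$ occurs, and $f_i(b)\ne f_i(a)$. Whenever $b_j=b$, the $j$th connector of $\omega$ belongs to a retained candidate with label $b$ whose $j$th cell is that of our wire. Its origin is the origin of our wire plus
$$\sum_{j'<j}\big(f^{(j')}(a)-f^{(j')}(b),\ c^{(j')}(a)-c^{(j')}(b)\big).$$
Levels below $i$ contribute nothing to this sum. Within $I$, level $i$ is active exactly at the last time of each sub-block, and higher levels can be active only at the last time of $I$. So the sum is constant on each sub-block, and grows by the vector $\eta$ of Claim \ref{cl:thin} from one sub-block to the next. Therefore $b$ occurs in at most half of the sub-blocks. Now \eqref{eq:sub} gives $\kappa(I)\ge2^{2-i}E|I|/2$, which proves \eqref{eq:block}.

If some $b_j\ne a$ lies in $D_\nu(a)$, then $\kappa([m])\ge mE$ by (C3), since $b_m=a$. If not, the claim is \eqref{eq:block} with $i=\nu$.
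\end{proof}

Suppose $\omega$ avoids a fraction $\alpha_j$ of the wire's marked edges in the $j$th cell. A cell with $b_{j-1}=b_j=a$ contributes slack at least $\alpha_jE$, by the rigidity of $G$. The remaining cells number at most $2|\{j:b_j\ne a\}|$, and together they contribute at least $\kappa([m])$. By Claim \ref{cl:away}, the total slack is at least $2^{-\nu}E\sum_j\alpha_j$. This proves Lemma \ref{lem:prod}. \qed

\subsection{The First Product}

We now fix
$$U=2A^5\beta^2,\qquad R_i=AU(4\beta)^{i-1},\qquad R=R_h=R_1\beta L/4,\qquad g=A^4LU^2R/R_1.$$
Note that $L\le R\le LA^{O(1)}$ and $g\le L^2A^{O(1)}$, and that $LRR_1=g/A^2$.

\begin{lemma}\label{lem:first}
There are a wired graph $G_1$ with $M_1=Lg$ marked edges per wire, and a number $\Gamma$ with $3L^2R\le\Gamma\le3\beta^2M_1/A^2$, that have the following properties. Each wire is identified by a triple of nonnegative integers $(y,p,x)$ with $y<R$ and $x<L^2$. We call $y$ its \emph{velocity}.
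\begin{enumerate}
\item $G_1$ is $E_1$-rigid for $E_1=L/(\beta A^5)$. It has at most $L^3A^{O(1)}$ wires, overhead $O(1/A)$, and spread at most $\Gamma$.
\item For all wires $a,b$, we have $\slk_a(b)\le\Gamma(y_a-y_b)^2/R^2$.
\item If $a,b,b'$ have the same velocity, then $p_b\equiv p_{b'}\pmod{\beta L}$, and every walk from $s_b$ to $t_{b'}$ has $a$-slack at least
$$\max\left\{\frac{|p_b-p_{b'}|}{A^5},\ \frac{L(x_b-x_{b'})^2}{16\beta}\right\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:prod} to $G_0$ with $d=1$, $\nu=h$, $m=\lambda=L$, and $q=1$. For $w=(u,p,r)$, let
$$f_1(w)=uU+r\beta^2+(p\bmod\beta^2),\qquad f_i(w)=4\beta f_{i-1}(w)+\big(\lfloor p/\beta^i\rfloor\bmod\beta\big)\quad(i\ge2).$$
Then $f_i(w)<R_i=:B_i$, and $f_i(w)$ determines $u$, $r$, and $p\bmod\beta^{i+1}$. Put
$$y_w=f_h(w),\qquad \tau_w=2y_w,\qquad c_i(f)=(R/R_i)f^2.$$
We have $y_wR_i/R=f_i(w)+\vartheta_i(w)$ with $0\le\vartheta_i(w)<1/4$. Writing $\Delta_i=f_i(b)-f_i(a)$, we get $\sigma_i(a,b)=(R/R_i)\Delta_i(\Delta_i-2\vartheta_i(a))$ and $|\Delta_i|\le\frac43|y_a-y_b|R_i/R$. Since $\Delta_i$ is an integer,
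\begin{equation}\label{eq:sigma}
\frac{R\Delta_i^2}{2R_i}\le\sigma_i(a,b)\le\frac{3R\Delta_i^2}{2R_i}\le 3RR_i\frac{(y_a-y_b)^2}{R^2}.
\end{equation}
This proves (C1) and lets us take $K_i=2RR_i$. As $4^h=\beta^2$, we have
$$L\le X\le LR_1\beta^2=4\beta R\le L^2,\qquad \lambda K\le LRR_1\beta^2=g\beta^2/A^2.$$

If $a,b$ have directions $u,u'$, then $|\Delta_1|\ge|u-u'|U/2$. Hence $\lambda\sigma_1(a,b)/2\ge g(u-u')^2/(16A^4)\ge\slk_a(b)$, which is (C2). All members of $D_1(a)$ have direction $u$, so by Lemma \ref{lem:grid} a link from $b$ to $b'$ costs at least $|p_b-p_{b'}|/A^5$. Distinct members of $D_i(a)$ have values of $p$ at least $\beta^{i+1}$ apart, which gives (C3). Condition (C4) is immediate.

Let $G_1$ be the product and let $\Gamma=3LRX$. The wire with label $w=(u,p,r)$ and origin $x$ receives the triple $(y_w,p,x)$. The bounds on $\Gamma$ and Property 1 follow from the estimates above and Lemma \ref{lem:prod}. By \eqref{eq:fwd}, a wire of $G_1$ with label $b$ has total $a$-slack $L\sum_j\sigma^{(j)}(a,b)$. So Property 2 follows from \eqref{eq:sigma}.

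We turn to Property 3. The velocity determines all the steps, the direction $u$, and $p\bmod\beta L$. Define $P_u$ in every cell as in Lemma \ref{lem:grid}. A connector whose label $w$ has direction $u'$ changes $P_u$ by $g|u-u'|\le A^5\slk_a(w)$. By \eqref{eq:fwd} and \eqref{eq:bwd}, both of its traversals have slack at least $\slk_a(w)$. Thus along every walk in $G_1$, the function $P_u$ changes by at most $A^5$ times the slack. It equals $p_b$ at $s_b$ and $p_{b'}$ at $t_{b'}$, which gives the first bound.

For the second, let $\gamma=(x_{b'}-x_b)/X\in[-1,1]$. For a $j$th connector with label $w$, write $\Delta=f^{(j)}(w)-f^{(j)}(a)$, so that $|\Delta|\le R^{(j)}$. By \eqref{eq:fwd}, \eqref{eq:sigma}, and Cauchy--Schwarz, its forward slack is at least
$$\frac{LR}{4}\cdot\frac{\Delta^2}{R^{(j)}}\ \ge\ \frac{LR}{4}\big(2\gamma\Delta-\gamma^2R^{(j)}\big).$$
By \eqref{eq:bwd}, its backward slack is at least $2LR\,R^{(j)}\ge-\frac{LR}{4}(2\gamma\Delta-\gamma^2R^{(j)})$. For each $j$, a walk from $s_b$ to $t_{b'}$ makes exactly one more forward than backward traversal of $j$th connectors. The signed sum of its values $\Delta$ is therefore $x_{b'}-x_b=\gamma X$. Summing, its slack is at least
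$$\frac{LR}{4}\big(2\gamma^2X-\gamma^2X\big)=\frac{LR(x_b-x_{b'})^2}{4X}\ge\frac{L(x_b-x_{b'})^2}{16\beta}.\qedhere$$
\end{proof}

\subsection{The Second Product}

Property 3 suggests that about $s\cdot\sqrt s$ wires of a given velocity can be reached from one of them at cost $sL$. A level that is active once every $s$ steps must therefore distinguish $s^{3/2}$ slopes in a unit square. The next lemma achieves this with a rounded paraboloid. The exponent $3/2$ is the one in the theorem of B\'ar\'any and Larman \cite{BL} on the integer hull of a three-dimensional ball.

For $J\ge1$, $\tau\in\R^2$, and $f\in\Z^2$, let
$$\psi_{J,\tau}(f)=\lceil|f|^2/J\rceil-\langle\tau,f\rangle+J|\tau|^2/4 .$$
Completing the square gives
\begin{equation}\label{eq:square}
|f-J\tau/2|^2/J\le\psi_{J,\tau}(f)\le|f-J\tau/2|^2/J+1.
\end{equation}

\begin{lemma}\label{lem:lattice}
Let $\tau$ be uniform in a translate of $[0,1]^2$. With probability at least $1-\pi/\beta$, the function $\psi_{J,\tau}$ has a unique minimizer on $\Z^2$ and its minimum is at most $4\beta/\sqrt J$.
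\end{lemma}

The proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:second}
There is an $L^3/(\beta^3A^5)$-rigid wired graph $G_2$ with $\ov(G_2)=O(\beta^2/A)$ and $\|G_2\|\le L^{14}A^{O(1)}$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:prod} to $G_1$ with $d=2$, $\nu=2h$, and $m=L^2$, after discarding some wires.

\emph{Creating gaps.} The quadratic cost in Property 3 could be evaded by changing $x$ a little at a time. To prevent this, write each $x<L^2$ in base $\beta$, with digit positions $0,\dots,2h-1$. The parities of the digits form one of $\beta^2$ patterns. Keep only the wires with the most common pattern. If two remaining wires have values of $x$ whose highest differing digit is in position $k$, then those digits differ by at least $2$, so the values differ by more than $\beta^k$.

Call two distinct remaining wires \emph{$i$-neighbors} if they have the same velocity, their values of $p$ differ by less than $\beta^iL$, and their values of $x$ agree in all digit positions $k\ge i/2$. Since the velocity determines $p\bmod\beta L$, a wire has at most $\beta^i\cdot\beta^{(i+1)/2}$ $i$-neighbors.

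\emph{The slopes and steps.} Let $Q=\lceil\sqrt R\rceil$ and $J_i=\beta^{i+3}$. Write each velocity as $y=y'Q+y''$ with $0\le y',y''<Q$. For each wire $w$, choose $\tau_w$ independently and uniformly from $(4y'_w+4,\,4y''_w+4)+[0,1]^2$. Discard $w$ if, for some $i\in[2h]$, the conclusion of Lemma \ref{lem:lattice} fails for $(J_i,\tau_w)$, or some $i$-neighbor $w'$ has
\begin{equation}\label{eq:close}
|\tau_w-\tau_{w'}|\le8\sqrt\beta\,J_i^{-3/4}.
\end{equation}
For a fixed $i$, this happens with probability at most
$$\pi/\beta+\beta^{(3i+1)/2}\cdot64\pi\beta J_i^{-3/2}=O(1/\beta).$$
So we can fix slopes for which at least half of the wires survive. With the survivors as its wire set, $G_1$ has overhead $O(\beta^2/A)$.

Let $c_i(f)=\lceil|f|^2/J_i\rceil$, and let $f_i(w)$ be the minimizer of $\psi_{J_i,\tau_w}$. Then
$$\sigma_i(a,b)=\psi_{J_i,\tau_a}(f_i(b))-\psi_{J_i,\tau_a}(f_i(a)),$$
so (C1) holds. By \eqref{eq:square},
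\begin{equation}\label{eq:near}
|f_i(w)-J_i\tau_w/2|\le2\sqrt\beta\,J_i^{1/4}\le J_i/2.
\end{equation}
The slopes lie in $[4,5Q]^2$, so we may take $B_i=3J_iQ$ and $K_i=19J_iQ^2$. Finally, set
$$q=J_1Q^2,\qquad\lambda=\lceil256\Gamma/q\rceil.$$
Since $q\le\Gamma$, we have $256\Gamma\le\lambda q\le257\Gamma$. As $\Gamma\ge3L^3$, condition (C4) holds.

\emph{Condition (C2).} If $y_a=y_b$, then $\slk_a(b)=0$ by Property 2. Otherwise let $N=\max\{|y_a'-y_b'|,|y_a''-y_b''|\}\ge1$. Then $|\tau_a-\tau_b|\ge3N$, so \eqref{eq:near} gives $|f_1(b)-J_1\tau_a/2|\ge J_1N$. Hence
$$\sigma_1(a,b)\ge J_1N^2-4\beta/\sqrt{J_1}\ge J_1N^2/2.$$
On the other hand, $|y_a-y_b|/R\le2QN/R\le8N/Q$. By Property 2,
$$\slk_a(b)\le64\Gamma N^2/Q^2\le\lambda\sigma_1(a,b)/2.$$
We have also shown that all members of $D_1(a)$ have the velocity of $a$.

\emph{Condition (C3).} Let $w,w'\in D_i(a)$ be distinct, and suppose that $\mu_a(w,w')<\beta^{i+1}E_1=\beta^iL/A^5$. Property 3 applies to every link, so $|p_w-p_{w'}|<\beta^iL$. If $x_w$ and $x_{w'}$ differ in digit position $k$, then some link changes that digit. This link changes $x$ by more than $\beta^k$, and so costs at least $L\beta^{2k}/(16\beta)$. It follows that $k<i/2$. Thus $w$ and $w'$ are $i$-neighbors. But $f_i(w)=f_i(w')$, so \eqref{eq:near} implies \eqref{eq:close}, and $w$ would have been discarded.

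\emph{The parameters.} Let $G_2$ be the product. It is rigid with parameter $2^{-2h}L^2E_1=L^3/(\beta^3A^5)$. We have $K=38hq$, so
$$\ov(G_2)=O(\beta^2/A)+O(h\Gamma/M_1)=O(\beta^2/A).$$
In particular, the overhead is at most $1$. Also $X=6h\beta^4L^2Q\le L^{5/2}A^{O(1)}$ and $q\le LA^{O(1)}$. So there are at most $L^5\cdot L\cdot L^3A^{O(1)}$ wires, each with $L^2M_1\le L^5A^{O(1)}$ marked edges. Therefore $\|G_2\|\le L^{14}A^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:span}]
Let $C_0$ be a constant with $\|G_2\|\le L^{14}A^{C_0}$. Put $A=\lceil\rho\rceil\beta^4$, and take the largest $h$ with $L^{14}A^{C_0}\le n$. If $c$ is small enough and $n$ is large, then $h=\Theta(\sqrt{\log n})$ and $A\le L^{1/10}$. By the maximality of $h$, we have $n\le L^{14}A^{C_0}2^{O(h)}$.

Take $\lfloor n/\|G_2\|\rfloor$ disjoint copies of the subdivision of $G_2$, and add isolated nodes to reach $n$ nodes. A subgraph with at most $\rho n$ edges has at most $2\rho\|G_2\|$ edges in some copy. Since $\ov(G_2)=O(1/(\rho\beta^2))\le1/(4\rho)$, Claim \ref{cl:count} applies to that copy. The error is at least
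$$L^3/(2\beta^3A^5)\ \ge\ n^{3/14}\big/\big(\rho\,2^{\sqrt{\log n}}\big)^{O(1)}.\qedhere$$
\end{proof}

\section{Lower Bounds for Emulators}

An emulator can replace a whole wire by one edge, so we now need more critical paths than nodes. As in \cite{HP,LVWX,BHVWX}, we use Hesse's device \cite{Hes} of alternating between two groups of coordinates. Our inner graphs are bicliques. The saving comes from letting many critical paths share each biclique edge. As in the hopset bounds of \cite{BH23,HXX}, it is enough that the number of paths sharing a segment falls in inverse proportion to its length.

Notation in this section is independent of the previous one, and implied constants may depend on $d$.

\begin{lemma}\label{lem:emul}
Let $d\ge2$ be even, and let $k\ge2$ and $r\ge2k^{1/d}$ be integers. There is a graph on $n_0=O(k^{d+2}r^{3d/2+2}\log^{d+1}k)$ nodes on which every emulator with error less than $k$ has $\Omega(n_0r^{d/2}/k)$ edges.
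\end{lemma}

\paragraph{The moves.} Let $I=\lceil(\log_2k)/d\rceil$, so that $2^{Id}\ge k$ and $2^I\le r$. For each \emph{round} $j\in[k]$, define a set of \emph{thresholds}
$$T_j=\{1,\dots,r-1\}\ \cup\ \bigcup_{i=1}^I\big\{b/2^i\in(0,r)\ :\ b\equiv2j+1\pmod{2\cdot4^i}\big\}.$$
Write each threshold in lowest terms as $b/a$. For $i\ge1$, at most $2r/2^i$ members of $T_j$ have denominator $2^i$. So $|T_j|<3r$, and the denominators sum to at most $S:=(2I+1)r$. We will use the following property.
\begin{itemize}
\item[($*$)] For $0\le i\le I$, every multiple of $2^{-i}$ in $(0,r)$ occurs as a threshold within any $4^i$ consecutive rounds.
\end{itemize}
Let $\Theta$ be the set of the $r2^I$ odd multiples of $2^{-I-1}$ in $(0,r)$. For $\vartheta\in\Theta$, let $x_j(\vartheta)$ and $z_j(\vartheta)$ be the sums of the denominators and of the numerators, respectively, of the members of $T_j$ below $\vartheta$. Then
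\begin{equation}\label{eq:thr}
z_j(\vartheta')-z_j(\vartheta)-\vartheta\big(x_j(\vartheta')-x_j(\vartheta)\big)=\sum_{\substack{b/a\in T_j\\ \text{between }\vartheta\text{ and }\vartheta'}}|b-a\vartheta|\ \le\ rS,
\end{equation}
and every term of the sum is positive.

Round $j$ consists of the \emph{layers} $2j-1$ and $2j$. The first $d/2$ coordinates are active in odd layers, and the others in even layers. In a layer $l$ of round $j$, the vector $\theta\in\Theta^d$ has the \emph{move} $(F_l(\theta),C_l(\theta))\in\Z^d\times\Z$. Here $F_l(\theta)$ has the entry $x_j(\theta_e)$ in each active coordinate $e$ and zero elsewhere, and $C_l(\theta)$ is the sum of $z_j(\theta_e)$ over the active coordinates. Each layer has at most $(3r)^{d/2}$ distinct moves.

\paragraph{The graph.} Let $X=kS$ and $q=drS$. A \emph{cell} is an integer triple $(l,x,z)$ with $0\le l\le2k$, $x\in\{0,\dots,2X-1\}^d$, and $0\le z<q$. For each cell $(l-1,x,z)$ and each move $(F,C)$ of layer $l$, put $z'=(z+C)\bmod q$. If $(l,x+F,z')$ is a cell, add a path on new nodes of length
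$$k+k(C+z-z')/q\in\{k,2k\}.$$
We call this path a \emph{connector}. Its first node is an \emph{exit} of $(l-1,x,z)$, and its last node is an \emph{entry} of $(l,x+F,z')$. In every cell, join each entry to each exit by an edge, called a \emph{switch}. The number of nodes is
$$n_0=O(k^2X^dq\,r^{d/2})=O(k^{d+2}r^{3d/2+2}\log^{d+1}k).$$

\paragraph{The critical paths.} For each $\theta\in\Theta^d$ and each cell $(0,x,z)$ with $x\in\{0,\dots,X-1\}^d$, following the moves of $\theta$ gives a \emph{critical path} with $2k$ connectors and $2k-1$ switches. We count critical paths by their triples $(\theta,x,z)$, so there are $X^dq(r2^I)^d$ of them. Each is determined by $\theta$ and any one of its cells.

\begin{claim}\label{cl:emul}
Let $\pi$ be a critical path, and let $\omega$ be a walk from its start to its end of length less than $|\pi|+k$. Then the connectors that $\omega$ traverses from end to end are those of $\pi$, once each and in order. Moreover, $\omega$ uses at least $k$ switches of $\pi$.
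\end{claim}
\begin{proof}
Delete from $\omega$ every excursion that enters a connector and comes back to the same end without reaching the other. Let $\theta$ be the vector of $\pi$. Give each exit of the cell $(l,x,z)$ the potential
$$l(k+1)+\frac kq\Big(\langle\theta,x\rangle-z+\sum_{l'\le l}\big(C_{l'}(\theta)-\langle\theta,F_{l'}(\theta)\rangle\big)\Big),$$
and give each entry this value minus $1$. As before, the slack of a traversal is its length minus the gain in potential. A switch has slack $0$ from entry to exit, and $2$ in reverse. A connector of layer $l$ with move $(F,C)$ has forward slack $k\sigma/q$, where
$$\sigma=C-C_l(\theta)-\langle\theta,F-F_l(\theta)\rangle.$$
By \eqref{eq:thr} we have $0\le\sigma\le q$, with $\sigma=0$ only for the move of $\theta$. So the backward slack is at least $k$.

The path $\pi$ has slack zero, so $\omega$ has slack less than $k$. It therefore crosses each layer exactly once, forward. Because $\omega$ and $\pi$ start and end in the same cells, the sum of the values $\sigma$ along $\omega$ is an integer multiple of $q$. This sum is less than $q$, so it is zero, and $\omega$ uses the connectors of $\pi$. In a cell where $\omega$ avoids the switch of $\pi$, it must use some switch in reverse. This happens fewer than $k/2$ times, and $2k-1-k/2\ge k$.
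\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:emul}]
Let $H$ be an emulator with error less than $k$. For each edge $e$ of $H$, fix a shortest path $P_e$ in the graph between its ends. The length of $P_e$ is at most the weight of $e$. For each critical path $\pi$, fix a shortest path in $H$ between its ends, and say that $\pi$ \emph{uses} the edges of this path. Replacing each such $e$ by $P_e$ gives a walk to which Claim \ref{cl:emul} applies. So there are at least $kX^dq(r2^I)^d$ triples $(\pi,e,s)$ in which $\pi$ uses $e$ and $s$ is a switch on both $\pi$ and $P_e$.

We show that each $e$ is in $O(2^{Id})$ triples. Suppose that $P_e$ contains exactly $N$ whole connectors. Then it meets at most $N+1$ cells.

If $N\le2$, then $P_e$ has at most $6$ switches, since a shortest path uses at most two edges of a biclique. A switch determines the moves in two consecutive layers, and hence the integer parts of all coordinates of $\theta$. So it lies on at most $2^{Id}$ critical paths.

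If $N\ge3$ and $e$ is used at all, then by Claim \ref{cl:emul} the $N$ connectors are consecutive connectors of every critical path that uses $e$. They cover $N'\ge N/4$ consecutive whole rounds. Let $i\le I$ be largest with $4^i\le N'$. By ($*$), at most $2^{(I-i)d}$ critical paths use $e$, and each gives at most $N+1$ triples. If $i<I$, then $N<4^{i+2}\le16\cdot2^{id}$. If $i=I$, then $N\le2k\le2\cdot2^{id}$. Either way there are $O(2^{Id})$ triples.

Hence $H$ has $\Omega(kX^dq\,r^d)=\Omega(n_0r^{d/2}/k)$ edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:emul}]
We may assume $C\ge1$. Let $\rho=Cn^{1/3-\eps}$ and $r=\lceil(C_1\rho k)^{2/d}\rceil$, where $C_1$ is a large constant. By Lemma \ref{lem:emul}, error less than $k$ requires more than $2\rho n_0$ edges on a graph with
$$n_0=O\big(k^{(d+1)(d+4)/d}\rho^{(3d+4)/d}\log^{d+1}k\big)$$
nodes. For $k=\lfloor n^\delta/\log n\rfloor$ and large $n$, this gives $n_0\le n$. Take $\lfloor n/n_0\rfloor$ disjoint copies and add isolated nodes. An emulator has no edges between different components. If it has at most $\rho n$ edges, then it has at most $2\rho n_0$ edges in some copy, and so its error is at least $k$.
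\end{proof}

\section{Conclusion}

At linear size, the optimal error exponent now lies between $3/14$ and $0.403$ for spanners, and between $1/9$ and $0.191$ for emulators. These intervals are disjoint, so insisting on a subgraph costs a polynomial factor in the error. Several questions remain.

\paragraph{The optimal exponents.} We do not know that either lower bound is tight. One visible inefficiency is that $G_1$ spends about $L^3$ wires to force error $L$, while using only about $L$ velocities and $L$ origins. A smaller inner graph with the same properties would improve Theorem \ref{thm:span}. We have also not optimized the dependence on $\rho$, so that theorem is informative only near linear size.

\paragraph{General compression.} The lower bound of \cite{AB} applies to every encoding of a graph by bits, because each of its critical paths can be lengthened independently of the others. Our emulator construction gives up this independence when it lets paths share switches. Does error $n^{1/9-o(1)}$ remain necessary for arbitrary encodings into $n^{1+o(1)}$ bits?

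\begin{thebibliography}{99}
\bibitem{AB} A. Abboud and G. Bodwin. The 4/3 additive spanner exponent is tight. \emph{J. ACM} 64(4), 2017. arXiv:1511.00700.
\bibitem{ACIM} D. Aingworth, C. Chekuri, P. Indyk, and R. Motwani. Fast estimation of diameter and shortest paths (without matrix multiplication). \emph{SIAM J. Comput.} 28(4), 1999.
\bibitem{Ban} W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. \emph{Math. Ann.} 296, 1993.
\bibitem{BL} I. B\'ar\'any and D. G. Larman. The convex hull of the integer points in a large ball. \emph{Math. Ann.} 312, 1998.
\bibitem{BKMP} S. Baswana, T. Kavitha, K. Mehlhorn, and S. Pettie. Additive spanners and $(\alpha,\beta)$-spanners. \emph{ACM Trans. Algorithms} 7(1), 2010.
\bibitem{BH22} G. Bodwin and G. Hoppenworth. New additive spanner lower bounds by an unlayered obstacle product. \emph{FOCS} 2022. arXiv:2207.11832.
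\bibitem{BH23} G. Bodwin and G. Hoppenworth. Folklore sampling is optimal for exact hopsets: confirming the $\sqrt n$ barrier. \emph{FOCS} 2023. arXiv:2304.02193.
\bibitem{BHVWX} G. Bodwin, G. Hoppenworth, V. Vassilevska Williams, N. Wein, and Z. Xu. Additive spanner lower bounds with optimal inner graph structure. \emph{ICALP} 2024. arXiv:2404.18337.
\bibitem{CE} D. Coppersmith and M. Elkin. Sparse sourcewise and pairwise distance preservers. \emph{SIAM J. Discrete Math.} 20(2), 2006.
\bibitem{Hes} W. Hesse. Directed graphs requiring large numbers of shortcuts. \emph{SODA} 2003.
\bibitem{Hop} G. Hoppenworth. Simple linear-size additive emulators. \emph{SOSA} 2024. arXiv:2310.17886.
\bibitem{HXX} G. Hoppenworth, Y. Xu, and Z. Xu. New separations and reductions for directed hopsets and preservers. \emph{SODA} 2025. arXiv:2411.08151.
\bibitem{HP} S.-E. Huang and S. Pettie. Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts. \emph{SIAM J. Discrete Math.} 35(3), 2021.
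\bibitem{LVWX} K. Lu, V. Vassilevska Williams, N. Wein, and Z. Xu. Better lower bounds for shortcut sets and additive spanners via an improved alternation product. \emph{SODA} 2022. arXiv:2110.15809.
\bibitem{TZ} Z. Tan and T. Zhang. Almost-optimal sublinear additive spanners. \emph{STOC} 2023.
\bibitem{VXX} V. Vassilevska Williams, Y. Xu, and Z. Xu. Simpler and higher lower bounds for shortcut sets. \emph{SODA} 2024. arXiv:2310.12051.
\end{thebibliography}

\appendix
\section{Lattice points near a paraboloid}\label{app}

We prove Lemma \ref{lem:lattice} using Banaszczyk's transference theorem \cite{Ban}: for a full rank lattice in $\R^D$, the covering radius times the length of a shortest nonzero vector of the dual lattice is at most $D/2$.

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
A minimizer exists by \eqref{eq:square}. Ties occur only for $\tau$ in a countable union of lines, so the minimizer is almost surely unique.

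Let $N=\sqrt J$ and $H=\sqrt\beta J^{1/4}$. Consider the following lattice and its dual:
\begin{align*}
\mathcal L&=\big\{\big(f/H,\ N(z-\langle\tau,f\rangle)\big):f\in\Z^2,\ z\in\Z\big\},\\
\mathcal L^*&=\big\{\big(H(v+k\tau),\ k/N\big):v\in\Z^2,\ k\in\Z\big\}.
\end{align*}
If $\mathcal L^*$ has a nonzero vector of length less than $1$, then $k\tau$ is within $1/H$ of $\Z^2$ for some integer $1\le k<N$. Each $k\tau$ is uniform modulo $\Z^2$, so this has probability at most $N\pi/H^2=\pi/\beta$.

Otherwise, every point of $\R^3$ is within $3/2$ of $\mathcal L$. So there are $f\in\Z^2$ and $z\in\Z$ with $|f-J\tau/2|\le3H/2$ and
$$\frac{9H^2}{4J}\ \le\ z-\langle\tau,f\rangle+\frac{J|\tau|^2}{4}\ \le\ \frac{9H^2}{4J}+\frac3N.$$
The middle expression equals $z-|f|^2/J+|f-J\tau/2|^2/J$. The left inequality thus gives $z\ge|f|^2/J$, and hence $z\ge\lceil|f|^2/J\rceil$. The right inequality now gives
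$$\psi_{J,\tau}(f)\le(9\beta/4+3)/\sqrt J\le4\beta/\sqrt J.\qedhere$$
\end{proof}

\end{document}
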